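\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{Oriented percolation with large mean degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider oriented percolation on $\Z^d\times\Z$ in which the arc from $(x,t)$ to $(x+y,t+1)$ is open with probability $q_y$. We show that an infinite open path exists as soon as $\sum_y q_y$ exceeds an absolute constant, in every dimension $d\geq 1$ and with no other assumption on $q$. This settles the truncation question for oriented percolation, raised by van Enter, de Lima and Valesin. We prove the corresponding result for the contact process. We also show that an epidemic with infection probability $C/k$ survives on every infinite connected graph of minimum degree at least $k$, where $C$ is an absolute constant.
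\end{abstract}

\maketitle

\section{Introduction}
Oriented percolation, which goes back to Broadbent and Hammersley \cite{BH57}, is a basic model for a population spreading in space and time. Given $q\colon \Z^d\to[0,1]$, one declares the arc from $(x,t)\in\Z^d\times\Z$ to $(x+y,t+1)$ to be \emph{open} with probability $q_y$, independently for all arcs. Let $\vec\theta(q)$ be the probability that infinitely many vertices can be reached from the origin along open arcs. If the mean degree $\sum_y q_y$ is less than one, then $\vec\theta(q)=0$ by a first moment calculation. Conversely, a large mean degree is known to give $\vec\theta(q)>0$ when $q$ has a prescribed shape, for example when it is constant on a box. For background on this model and on its continuous-time relative, the contact process, see \cite{BDS89,D84,L99}.

Much less is known when the shape of $q$ is arbitrary, and the standard test case is the \emph{truncation question}. Let $q^K$ be obtained from $q$ by setting $q_y=0$ whenever $|y|>K$. If $\sum_y q_y=\infty$, must $\vec\theta(q^K)$ be positive for some finite $K$?

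For undirected long-range percolation this problem was studied by Sidoravicius, Surgailis and Vares \cite{SSV99}, by Friedli and de Lima \cite{FL06}, and by B\"aumler \cite{B24}, among others. Recently Hartarsky, Severo and Teixeira \cite{HST26} proved that an isoperimetric inequality for the edge weights of an undirected graph implies percolation. We refer to their paper for the present state of the undirected problem, and of the related question of Benjamini and Schramm \cite{BS96} on isoperimetric dimension.

The oriented question was raised by van Enter, de Lima and Valesin \cite{ELV16}. They answered it, for percolation and for the contact process, in certain models with $d\geq 2$ in which all long arcs are parallel to the axes. Alves, Hil\'ario, de Lima and Valesin \cite{AHLV17} treated every dimension under a stronger hypothesis on $q$.

\begin{theorem}[\cite{AHLV17}]\label{t:known}
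If $q_y$ does not tend to zero as $|y|\to\infty$, then $\vec\theta(q^K)>0$ for all large $K$.
\end{theorem}

Further sufficient conditions were found by Campos and de Lima \cite{CL22}. To our knowledge the general question has remained open, even for $d=1$. It is not covered by results on undirected graphs, since an undirected open path may traverse arcs in the wrong direction.

We answer the question in a quantitative form: a large mean degree is sufficient by itself.

\begin{theorem}\label{t:oriented}
Let $d\geq 1$, let $q\colon\Z^d\to[0,1]$, and suppose that $W:=\sum_y q_y\geq 10^6$. Then
\[
\vec\theta(q)\ \geq\ 1-2e^{-W/8}.
\]
In particular, if $\sum_y q_y=\infty$, then $\vec\theta(q^K)\to 1$ as $K\to\infty$.
\end{theorem}

Only the constants can be improved here. Indeed, $W\geq 1$ is necessary for survival, and if $q\leq \frac12$, then with probability at least $e^{-2W}$ no open arc leaves the origin.

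The time coordinate plays no special role in the proof. Given $p\colon\Z^d\setminus\{0\}\to[0,1]$, open each arc from $x$ to $x+y$ independently with probability $p_y$, and let $\theta(p)$ be the probability that infinitely many vertices can be reached from the origin.

\begin{theorem}\label{t:truncation}
Suppose that $\sum_y p_y=\infty$ and that the support of $p$ is not contained in a line through the origin. Then $\theta(p^K)\to 1$ as $K\to\infty$.
\end{theorem}

The condition on the support is needed, since a one-dimensional model of finite range with all $p_y<1$ does not percolate. For symmetric $p$, Theorem \ref{t:truncation} is equivalent to the undirected statement, for which we claim no novelty. The point is that $p$ may be entirely one-sided.

In the \emph{contact process} with rates $\lambda(x,y)$, an infected vertex $x$ infects $y$ at rate $\lambda(x,y)$ and recovers at rate one.

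\begin{theorem}\label{t:contact}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $d\geq1$, and let $(\lambda_y)_{y\in\Z^d\setminus\{0\}}$ be non-negative and finitely supported, with $\sum_y\lambda_y\geq C$. Then the contact process with rates $\lambda(x,x+y)=\lambda_y$, started from one infected vertex, survives forever with probability at least $1-\varepsilon$.
\end{theorem}

This answers the truncation question for the contact process as well.

Translation invariance is not essential either, and our last result concerns arbitrary graphs of large minimum degree. In the \emph{$p$-epidemic} on a graph $G$, each vertex which is infected at time $t\in\{0,1,\ldots\}$ passes the infection to each of its neighbours independently with probability $p$. The vertices infected at time $t+1$ are exactly those which received it.

\begin{theorem}\label{t:degree}
Let $G$ be a connected, locally finite graph with $\delta(G)\geq k\geq 1$, let $H\geq 2\cdot 10^6$, and let $p\geq 1-e^{-H/k}$ (for instance, $p\geq H/k$).
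\begin{enumerate}[(i)]
\item If $G$ is infinite, then the $p$-epidemic started from any one vertex survives forever with probability at least $1-2e^{-H/16}$.
\item If $G$ has $n$ vertices, then the $p$-epidemic started from $V(G)$ is still alive at time $\lceil e^n\rceil$ with probability at least $1-e^{-n}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:regular}
There is a constant $C$ such that the following holds for the contact process with rate $\lambda\geq C/k$ on each edge of a connected $k$-regular graph $G$. If $G$ is infinite, then the process started from one vertex survives forever with probability at least $\frac12$. If $G$ has $n$ vertices, then the process started from $V(G)$ is alive at time $e^n/C$ with probability at least $1-e^{-n}$.
\end{corollary}

On a $k$-regular graph the expected number of infected vertices decays exponentially when $p$ or $\lambda$ is below $1/k$, so the order $1/k$ is correct. Long survival was previously shown under an expansion hypothesis \cite{GMT05}, and for rates above the critical rate of $\Z$ \cite{MMVY16,SV17}. We have not optimised our constants, and our argument does not reach the branching process threshold.

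\begin{question}
Let $\varepsilon>0$ and let $k$ be large. Does the $\frac{1+\varepsilon}{k}$-epidemic survive with positive probability on every infinite, connected, locally finite graph with minimum degree at least $k$?
\end{question}

All of the above results will be deduced from one lemma. A \emph{network} is a loopless digraph $D=(V,E)$ with weights $w\colon E\to(0,\infty)$, in which each arc $e$ is open with probability $1-e^{-w(e)}$, independently of the others. For $S\subseteq V$, let $\partial^+S$ and $\partial^-S$ be the sets of arcs leaving and entering $S$, and let $\partial S$ be their union. The lemma is a directed counterpart of the theorem in \cite{HST26}.

\begin{lemma}\label{l:key}
Let $D=(V,E)$ be a network on $N$ vertices, let $A,Z\subseteq V$ be disjoint and non-empty, let $M>0$, and let $\psi\colon[N]\to(0,\infty)$ be non-decreasing. Suppose that
\begin{enumerate}[(a)]
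\item\label{a:balance} $w(\partial^+\{x\})\geq w(\partial^-\{x\})$ for every $x\in V\setminus Z$;
\item\label{a:iso} $w(\partial S)\geq\psi(|S|)$ for every non-empty $S\subseteq V\setminus(A\cup Z)$, and $\sum_{j=1}^N\frac1{j\psi(j)}\leq 10^{-5}$;
\item\label{a:cut} $w(\partial S)\geq M$ whenever $A\subseteq S\subseteq V\setminus Z$.
\end{enumerate}
Then
\[
\P(\text{there is no open directed path from $A$ to $Z$})\ \leq\ 2e^{-M/8}.
\]
\end{lemma}

Section \ref{s:prelim} collects three elementary tools, and Lemma \ref{l:key} is proved in Section \ref{s:key}. We deduce Theorems \ref{t:oriented} and \ref{t:truncation} in Section \ref{s:lattice}, Theorem \ref{t:degree} in Section \ref{s:degree}, and the results on the contact process in Section \ref{s:contact}.

\subsection*{Notation} We write $[N]=\{1,\ldots,N\}$ and $z_+=\max\{z,0\}$. For a set $B$ of arcs, $w(B)$ denotes its total weight. Arcs of weight zero are regarded as absent, and arcs which are not open are \emph{closed}. Logarithms are to base $e$.

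\section{Preliminaries}\label{s:prelim}
Our first tool says that an adaptive search is unlikely to see much closed weight and few open arcs.

\begin{lemma}\label{l:expose}
Suppose that arcs of a finite network are exposed one at a time, each at most once, and that the choice of the next arc, or the decision to stop, depends only on the outcomes so far. Then the probability of stopping with exactly $t$ open arcs exposed, and with exposed closed arcs of total weight at least $W$, is at most $2^te^{-W/2}$.
\end{lemma}
\begin{proof}
Start with the number $1$. On exposing an arc $e$, multiply by $e^{w(e)/2}$ if it is closed and by $\frac12$ if it is open. Writing $z=e^{-w(e)/2}$, the conditional expectation of this factor is
\[
z+\frac{1-z^2}{2}=1-\frac{(1-z)^2}{2}\leq 1.
\]
Hence the final product has expectation at most $1$. On the event in question it is at least $2^{-t}e^{W/2}$, and we conclude by Markov's inequality.
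\end{proof}

Next, we need a family of functions which are comparable to $|z|$, but have a prescribed amount of convexity at each scale.

\begin{lemma}\label{l:convex}
Let $\gamma\colon(0,1]\to[0,\infty)$ be non-decreasing with $\int_0^1\frac{\gamma(s)}s\,ds\leq1$, and let
\[
F(z):=|z|+\int_0^1(|z|-s)_+\frac{\gamma(s)}{s}\,ds.
\]
Then $F$ is even and convex, $F(0)=0$, and
\begin{equation}\label{e:slope}
z'-z\leq F(z')-F(z)\leq 2(z'-z)\qquad\text{for }0\leq z\leq z'.
\end{equation}
Moreover, if $a\in[-1,0]$, $b\in[-1,1]$ and $\eta\in(0,1]$ satisfy $2b-a\geq\eta$, then
\begin{equation}\label{e:gap}
J(a,b):=F(a)+F(b)-2F\left(\frac{a+b}2\right)\geq\frac{\eta}{64}\,\gamma\left(\frac\eta{16}\right).
\end{equation}
\end{lemma}
\begin{proof}
Only \eqref{e:gap} needs an argument. Let $\ell:=b-a$. Then $\ell\geq\frac{\eta+|a|}{2}$, so $\ell\geq\frac\eta2$ and $[a,b]\subseteq[-2\ell,\ell]$. For each $s\in\R$, the second difference in \eqref{e:gap} of either of the functions $z\mapsto(z-s)_+$ and $z\mapsto (s-z)_+$ equals $(\min\{s-a,b-s\})_+$. Therefore
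\[
J(a,b)\geq\int_a^b\min\{s-a,b-s\}\frac{\gamma(|s|)}{|s|}\,ds.
\]
The points $s$ in the middle half of $[a,b]$ with $|s|\geq\frac\ell8$ form a set of measure at least $\frac\ell4$. On this set the minimum is at least $\frac\ell4$, and we have $|s|\leq2\ell$ and $\gamma(|s|)\geq\gamma(\frac\eta{16})$. Thus $J(a,b)\geq\frac{\ell}{32}\gamma(\frac\eta{16})$, which gives \eqref{e:gap}.
\end{proof}

Finally, we record the planar case of the Loomis--Whitney inequality \cite{LW49}. For a finite set $S\subseteq\Z^d$ and a non-zero $y\in\Z^d$, let $b_y(S):=|\{x\in S\colon x+y\notin S\}|$. Note that $b_y(S)\geq1$ if $S$ is non-empty.

\begin{lemma}\label{l:LW}
If $y$ and $z$ are linearly independent, then $b_y(S)b_z(S)\geq|S|$.
\end{lemma}
\begin{proof}
Given $x\in S$, let $x'$ be the last point of $S$ in the sequence $x,x+y,x+2y,\ldots$, and let $x''$ be the last point of $S$ in the sequence $x,x+z,x+2z,\ldots$. These points are counted by $b_y(S)$ and $b_z(S)$ respectively. They determine $x$, as the only common point of the lines $x'+\R y$ and $x''+\R z$.
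\end{proof}

\section{Keeping the frontier large: proof of Lemma \ref{l:key}}\label{s:key}
Our exploration resembles the tree branching phase in the work of Erde, Kang and Krivelevich \cite{EKK21} on complete minors in random subgraphs, which builds on that of Frieze and Krivelevich \cite{FK13}. There the edges at the frontier of a growing tree are exposed sequentially, while the frontier is kept proportional to the size of the tree. The probability of getting stuck is then exponentially small in the progress already made, and so it can be summed over all steps. The growth can only be obstructed if the frontier sends many edges into the part already built. In that case they stop, and use these edges to find a minor.

We are not allowed to stop, and so we will let the frontier move ahead of the explored region. We keep a set $X$ of vertices believed to be reachable from $A$, and a set $Y$ of vertices believed not to be. Our frontier is a level set of the function of least energy which is $1$ on $X$ and $0$ on $Y$. An open arc leaving this level set shows that one of its ends lies on the wrong side. We guess which one, and correct it. Each correction raises the least energy by a large constant, so the frontier grows linearly, and this pays for a union bound over the guesses.

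Bounding the number of mistakes by the growth of an energy is an idea from online learning, see Littlestone \cite{L88} and, for labellings of graphs, Herbster and Lever \cite{HL09}. The union bound over short encodings is in the spirit of Kleitman and Winston \cite{KW82}. Potential theory was used to control cutsets in undirected percolation by Easo, Severo and Tassion \cite{EST25}.

\begin{proof}[Proof of Lemma \ref{l:key}]
We first define the energy, and then describe the exploration.

\subsubsection*{The Energy:}
Let $\kappa:=2\cdot10^4$. For $s\in(0,1]$, let $\gamma(s):=\kappa/\psi(j)$, where $j\in[N]$ is minimal such that $s\geq\frac1{128j^2}$, and let $\gamma(s):=0$ if there is no such $j$. Then $\gamma$ is non-decreasing, and
\begin{equation}\label{e:gamma}
\gamma(s)\geq\frac\kappa{\psi(j)}\qquad\text{whenever $j\in[N]$ and }\frac1{128j^2}\leq s\leq 1.
\end{equation}
By (\ref{a:iso}),
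\[
\int_0^1\frac{\gamma(s)}s\,ds=\kappa\left(\frac{\log128}{\psi(1)}+\sum_{j=2}^N\frac{2}{\psi(j)}\log\frac j{j-1}\right)\leq5\kappa\sum_{j=1}^N\frac1{j\psi(j)}\leq1.
\]
Let $F$ be the function given by Lemma \ref{l:convex}. The \emph{energy} of $f\colon V\to\R$ is
\[
\En(f):=\sum_{e=(x,y)\in E}w(e)F\big(f(x)-f(y)\big).
\]
Since $F$ is even, the energy does not depend on the directions of the arcs.

A \emph{labelling} is a pair $(X,Y)$ of disjoint sets with $A\subseteq X$ and $Z\subseteq Y$. A function is \emph{admissible} for $(X,Y)$ if it equals $1$ on $X$ and $0$ on $Y$. Let $\Phi(X,Y)$ be the infimum of $\En$ over the admissible functions. Truncating a function to $[0,1]$ does not increase its energy, so by compactness the infimum is attained by a function with values in $[0,1]$. We fix one such function $f_{X,Y}$ for each labelling.

The following claim, whose proof we postpone, says that contradicting $f_{X,Y}$ at a single vertex is expensive.

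\begin{claim}\label{c:gain}
Let $(X,Y)$ be a labelling and let $v\notin X\cup Y$.
\begin{enumerate}[(i)]
\item If $f_{X,Y}(v)\leq\frac12$, then $\Phi(X\cup\{v\},Y)\geq\Phi(X,Y)+20$.
\item If $f_{X,Y}(v)\geq\frac12$, then $\Phi(X,Y\cup\{v\})\geq\Phi(X,Y)+20$.
\end{enumerate}
\end{claim}

We start from $(X_0,Y_0):=(A,Z)$. Writing $f=f_{A,Z}$, it follows from \eqref{e:slope} and (\ref{a:cut}) that
\begin{equation}\label{e:start}
\Phi(X_0,Y_0)\geq\sum_{e=(x,y)\in E}w(e)|f(x)-f(y)|=\int_0^1w\big(\partial\{f>s\}\big)\,ds\geq M.
\end{equation}

\subsubsection*{The Exploration:}
Fix an ordering of $E$ and a sequence of \emph{guesses} $\xi=(\xi_1,\xi_2,\ldots)$ with entries in $\{0,1\}$. At the start of step $t\geq0$ we have a labelling $(X_t,Y_t)$ such that:
\begin{enumerate}
\item\label{i:energy} $\Phi(X_t,Y_t)\geq M+20t$;
\item\label{i:open} exactly $t$ open arcs have been exposed, and each of them has its head in $X_t$ or its tail in $Y_t$.
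\end{enumerate}
By \eqref{e:start}, this holds for $t=0$. Let
\[
S_t:=\left\{x\in V\colon f_{X_t,Y_t}(x)>\tfrac12\right\},
\]
so that $X_t\subseteq S_t\subseteq V\setminus Y_t$. We call $\partial^+S_t$ the \emph{frontier}. We expose the previously unexposed arcs of the frontier one by one, in the fixed order, until we find an open arc. If there is none, then the exploration \emph{halts at step $t$}. Otherwise let $(x,y)$ be the open arc found, where $x\in S_t$ and $y\notin S_t$.
\begin{itemize}
\item If $\xi_{t+1}=1$, then we \emph{abort} if $y\in Y_t$, and otherwise we set $(X_{t+1},Y_{t+1}):=(X_t\cup\{y\},Y_t)$.
\item If $\xi_{t+1}=0$, then we \emph{abort} if $x\in X_t$, and otherwise we set $(X_{t+1},Y_{t+1}):=(X_t,Y_t\cup\{x\})$.
\end{itemize}
If we do not abort, then the vertex added lies outside $X_t\cup Y_t$, and Claim \ref{c:gain} applies to it. Hence properties (\ref{i:energy}) and (\ref{i:open}) hold at the start of step $t+1$. Since every step labels a new vertex, the exploration eventually halts or aborts.

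Let us show that the frontier is large. The indicator function of $S_t$ is admissible for $(X_t,Y_t)$ and $F(1)\leq2$, so $\Phi(X_t,Y_t)\leq2w(\partial S_t)$. Summing (\ref{a:balance}) over the vertices of $S_t$ gives $w(\partial^+S_t)\geq w(\partial^-S_t)$. Therefore
\begin{equation}\label{e:frontier}
w(\partial^+S_t)\geq\frac{w(\partial S_t)}2\geq\frac{M+20t}4.
\end{equation}
By property (\ref{i:open}), none of the open arcs exposed before step $t$ lies in $\partial^+S_t$. So, if the exploration halts at step $t$, then every arc of $\partial^+S_t$ has been exposed and is closed. For our fixed $\xi$, Lemma \ref{l:expose} and \eqref{e:frontier} now give
\begin{equation}\label{e:halt}
\P(\text{the exploration halts at step }t)\leq2^t\exp\left(-\frac{M+20t}8\right).
\end{equation}
Note that this event depends on $\xi$ only through $\xi_1,\ldots,\xi_t$.

\subsubsection*{The Union Bound:}
Let $R$ be the set of vertices reachable from $A$ along open arcs, and suppose that $R\cap Z=\emptyset$. We claim that the exploration halts for some $\xi$.

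We choose the guesses so that $X_t\subseteq R$ and $Y_t\cap R=\emptyset$ for all $t$, which is true for $t=0$. Suppose that the open arc $(x,y)$ is found in step $t$. If $y\in R$, then $y\notin Y_t$, and we take $\xi_{t+1}=1$. If $y\notin R$, then $x\notin R$ because the arc is open. Thus $x\notin X_t$, and we take $\xi_{t+1}=0$. In both cases we do not abort and the two conditions are preserved, so this exploration halts.

Summing \eqref{e:halt} over $t$ and over the $2^t$ possible values of $(\xi_1,\ldots,\xi_t)$, we obtain
\[
\P(R\cap Z=\emptyset)\leq e^{-M/8}\sum_{t\geq0}\left(4e^{-5/2}\right)^t\leq2e^{-M/8}.\qedhere
\]
\end{proof}

We now supply the missing proof.

\begin{proof}[Proof of Claim \ref{c:gain}]
We prove (i). Part (ii) follows by the same argument, after exchanging $X$ and $Y$ and replacing each function $f$ by $1-f$.

Let $f:=f_{X,Y}$ and $g:=f_{X\cup\{v\},Y}$, and define
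\[
u:=(2g-f-1)_+.
\]
Then $u$ takes values in $[0,1]$, it vanishes on $X\cup Y$, and $u(v)=1-f(v)\geq\frac12$. Let $u_1>\cdots>u_r>u_{r+1}=0$ be its distinct values. For $j\in[r]$, let $U_j:=\{x\colon u(x)\geq u_j\}$ and $d_j:=u_j-u_{j+1}$. Each $U_j$ is disjoint from $X\cup Y$ and has at least $j$ elements. Hence, using (\ref{a:iso}),
\begin{equation}\label{e:levels}
w(\partial U_j)\geq\psi(j)\qquad\text{and}\qquad\sum_{j=1}^rd_j\geq\frac12.
\end{equation}

Consider an arc, in either direction, between two vertices $x$ and $y$ with $u(x)>u(y)$. We call it \emph{good} if $f(x)\leq f(y)$. We first show that good arcs carry at least a third of the weight of each $\partial U_j$. Subtract a small $\varepsilon>0$ from $f$ on $U_j$. The new function is admissible for $(X,Y)$, so its energy is at least $\En(f)$. By \eqref{e:slope}, the contribution of a good arc $e\in\partial U_j$ increases by at most $2\varepsilon w(e)$, and that of any other arc $e\in\partial U_j$ decreases by at least $\varepsilon w(e)$. No other contribution changes. So the good arcs have weight at least $\frac13w(\partial U_j)$, as required.

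For an arc $e$ with ends $x$ and $y$, let $J_e:=J\big(f(x)-f(y),\,g(x)-g(y)\big)$. This is non-negative, and does not depend on the order of the ends. Suppose that $e$ is good, with $u(x)>u(y)$. Then $a:=f(x)-f(y)\leq0$, and $b:=g(x)-g(y)$ satisfies
\[
2b-a\geq u(x)-u(y)=\sum_{j\colon e\in\partial U_j}d_j.
\]
By \eqref{e:gap} and the monotonicity of $\gamma$,
\begin{equation}\label{e:good}
J_e\geq\frac1{64}\sum_{j\colon e\in\partial U_j}d_j\,\gamma\left(\frac{d_j}{16}\right).
\end{equation}

The function $\frac{f+g}2$ is admissible for $(X,Y)$, so its energy is at least $\En(f)$. Together with \eqref{e:levels} and \eqref{e:good}, this yields
\[
\En(g)-\En(f)\geq\En(f)+\En(g)-2\En\left(\frac{f+g}2\right)=\sum_{e\in E}w(e)J_e\geq\frac1{192}\sum_{j=1}^r\psi(j)\,d_j\,\gamma\left(\frac{d_j}{16}\right).
\]
The $d_j$ with $d_j<\frac1{8j^2}$ add up to at most $\frac{\pi^2}{48}<\frac14$, so by \eqref{e:levels} the remaining $d_j$ add up to at least $\frac14$. For each remaining $j$ we have $\psi(j)\gamma(\frac{d_j}{16})\geq\kappa$, by \eqref{e:gamma}. Thus $\En(g)-\En(f)\geq\frac\kappa{768}>20$.
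\end{proof}

Lemma \ref{l:key} passes to infinite networks by exhaustion.

\begin{corollary}\label{c:infinite}
Let $D$ be an infinite, locally finite network with $w(\partial^+\{x\})\geq w(\partial^-\{x\})$ for every vertex $x$. Suppose that $w(\partial S)\geq\psi(|S|)$ for every finite non-empty set $S$, where $\psi$ is positive and non-decreasing and $\sum_{j\geq1}\frac1{j\psi(j)}\leq10^{-5}$. Then, for each vertex $o$, the set $R$ of vertices reachable from $o$ along open arcs is finite with probability at most $2e^{-\psi(1)/8}$.
\end{corollary}
\begin{proof}
Let $V'$ be a finite set of vertices containing $o$, and let $Z$ be the set of vertices outside $V'$ which share an arc with $V'$. Apply Lemma \ref{l:key} to the finite network formed by the arcs meeting $V'$, with $A=\{o\}$ and $M=\psi(1)$. This gives $\P(R\subseteq V')\leq2e^{-\psi(1)/8}$. Now let $V'$ increase to the whole vertex set.
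\end{proof}

\section{The lattice case: proof of Theorems \ref{t:oriented} and \ref{t:truncation}}\label{s:lattice}
Let $(w_y)_{y\in\Z^d\setminus\{0\}}$ be non-negative and finitely supported, and consider the network on $\Z^d$ in which the arc from $x$ to $x+y$ has weight $w_y$. Let
\[
W:=\sum_yw_y\qquad\text{and}\qquad W^*:=\min_L\sum_{y\notin L}w_y,
\]
where the minimum is over all lines $L$ through the origin.

\begin{lemma}\label{l:lattice}
If $WW^*\geq3\cdot10^{11}$, then with probability at least $1-2e^{-W/8}$ infinitely many vertices can be reached from the origin.
\end{lemma}
\begin{proof}
Every vertex has in-weight and out-weight $W$. If $S$ is finite and non-empty, then
\[
w(\partial S)\geq w(\partial^+S)=\sum_yw_yb_y(S)\geq W.
\]
By Lemma \ref{l:LW}, the vectors $y$ with $b_y(S)<\sqrt{|S|}$ are pairwise linearly dependent, so they lie on a single line. Hence also $w(\partial S)\geq W^*\sqrt{|S|}$. We may therefore take
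\[
\psi(j):=\max\big\{W,W^*\sqrt j\big\}\geq\sqrt{WW^*}\,j^{1/4}.
\]
Since $\sum_{j\geq1}j^{-5/4}\leq5$, we have $\sum_j\frac1{j\psi(j)}\leq5/\sqrt{WW^*}\leq10^{-5}$, and Corollary \ref{c:infinite} applies with $\psi(1)=W$.
\end{proof}

As $1-e^{-z}\leq z$, a model in which arcs are open with given probabilities dominates the network which has these probabilities as its weights.

\begin{proof}[Proof of Theorem \ref{t:oriented}]
We apply Lemma \ref{l:lattice} in $\Z^{d+1}$, giving the vector $(y,1)$ weight $q^K_y$. The total weight $W_K$ tends to $W$, so $W_K\geq9\cdot10^5$ for large $K$. A line through the origin contains at most one of the vectors $(y,1)$, and so the weight outside any line is at least $W_K-1$. Hence, for large $K$,
\[
\vec\theta(q)\geq\vec\theta(q^K)\geq1-2e^{-W_K/8},
\]
and both statements follow on letting $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:truncation}]
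Fix linearly independent vectors $y$ and $z$ in the support of $p$, and consider the weights $p^K$. For large $K$ we have $W^*\geq\min\{p_y,p_z\}>0$, while $W\to\infty$ as $K\to\infty$. The result follows from Lemma \ref{l:lattice}.
\end{proof}

\section{The minimum degree case: proof of Theorem \ref{t:degree}}\label{s:degree}
By monotonicity we may assume that $p=1-e^{-H/k}$. Let $D$ be the network on $V(G)\times\Z$ with an arc of weight $H/k$ from $(x,t)$ to $(y,t+1)$ for each ordered pair $(x,y)$ of adjacent vertices. The epidemic started from a set $I$ consists of the vertices reachable from $I\times\{0\}$. Every vertex of $D$ has equal in-weight and out-weight. Let $n:=|V(G)|$, which may be infinite.

For a finite set $S\subseteq V(D)$, let $S_t:=\{x\colon(x,t)\in S\}$. Let $\mathrm{vol}(S_t)$ be the sum of the degrees in $G$ of the vertices of $S_t$, and let $B_t$ be the number of arcs of $\partial S$ between times $t$ and $t+1$. Each arc which starts in $S_t\times\{t\}$ either ends in $S_{t+1}\times\{t+1\}$ or lies in $\partial S$, and so
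\begin{equation}\label{e:volume}
\mathrm{vol}(S_t)\leq\mathrm{vol}(S_{t+1})+B_t.
\end{equation}

\begin{claim}\label{c:iso}
Every finite non-empty $S\subseteq V(D)$ satisfies $w(\partial S)\geq\psi(|S|)$, where
\[
\psi(j):=\frac H2\min\big\{j^{1/3},n\big\}.
\]
\end{claim}

\begin{proof}[Proof of Theorem \ref{t:degree}]
Suppose first that $G$ is infinite. Since $\sum_{j\geq1}j^{-4/3}\leq4$, we have $\sum_j\frac1{j\psi(j)}\leq\frac8H\leq10^{-5}$. Each generation of the epidemic is finite, so (i) follows from Claim \ref{c:iso} and Corollary \ref{c:infinite}.

Now suppose that $n$ is finite, and let $T:=\lceil e^n\rceil$. We apply Lemma \ref{l:key} to the part of $D$ between times $0$ and $T$, with $A:=V(G)\times\{0\}$ and $Z:=V(G)\times\{T\}$. Condition (\ref{a:balance}) is clear. This network has $N=n(T+1)$ vertices, and $1+\log N\leq3n$, so
\[
\sum_{j=1}^N\frac1{j\psi(j)}\leq\frac2H\left(4+\frac{1+\log N}n\right)\leq\frac{14}H\leq10^{-5}.
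\]
With Claim \ref{c:iso}, this gives (\ref{a:iso}). If $S$ contains $A$ and is disjoint from $Z$, then \eqref{e:volume} implies that $\sum_{t=0}^{T-1}B_t\geq\mathrm{vol}(S_0)\geq kn$. Thus (\ref{a:cut}) holds with $M=Hn$, and the epidemic is extinct at time $T$ with probability at most $2e^{-Hn/8}\leq e^{-n}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{c:iso}]
Let $b:=|\partial S|/k$, so that $w(\partial S)=Hb$, and let $m:=\max_t|S_t|$. Since $S_t$ is empty for large $t$, iterating \eqref{e:volume} gives $k|S_t|\leq\mathrm{vol}(S_t)\leq|\partial S|$ for all $t$. Hence $m\leq b$.

If $m\leq\frac k2$, then at least $\frac k2$ arcs of $\partial^+S$ start at each vertex of $S$, and so $b\geq\frac{|S|}2$. We may therefore assume that $k<2m\leq2b$.

Suppose that $B_t\geq1$ whenever $S_t\neq\emptyset$. Then at most $|\partial S|=kb\leq2b^2$ of the sets $S_t$ are non-empty. Hence $|S|\leq2b^2m\leq2b^3$, and so $b\geq\frac12|S|^{1/3}$.

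Otherwise, there is a $t$ with $S_t\neq\emptyset$ and $B_t=0$. Then all neighbours of $S_t$ lie in $S_{t+1}$, and all neighbours of $S_{t+1}$ lie in $S_t$. Since $G$ is connected, $S_t\cup S_{t+1}=V(G)$. Thus $n$ is finite and $b\geq m\geq\frac n2$.
\end{proof}

\section{Continuous time: proof of Theorem \ref{t:contact} and Corollary \ref{c:regular}}\label{s:contact}
We compare the contact process with a network. Some care is needed, because one recovery affects many infections at once. We remove this dependence with a splitting device of the kind used by Liggett, Schonmann and Stacey \cite{LSS97}.

\begin{lemma}\label{l:compare}
Let $H\geq1$ and $\tau:=\frac14e^{-8H}$. Consider a contact process on a countable set $V$, such that the pairs with $\lambda(x,y)>0$ form a locally finite loopless digraph and $\sum_y\lambda(x,y)=\Lambda\geq2H/\tau$ for every $x$. Let $D$ be the network on $V\times\Z$ in which the arc from $(x,t)$ to $(x,t+1)$ has weight $H$, and the arc from $(x,t)$ to $(y,t+1)$ has weight $H\lambda(x,y)/\Lambda$ for $y\neq x$.

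Then there is a coupling such that the following holds for all $I\subseteq V$ and all integers $T\geq1$. If $D$ has an open path from $I\times\{0\}$ to $V\times\{T\}$, then the contact process started from $I$ is alive at time $T\tau$.
\end{lemma}
\begin{proof}
By monotonicity we may scale the rates down so that $\Lambda\tau=2H$. We use the graphical construction of the process from Poisson recovery times and infection arrows, see \cite{L99}. Let $I_t:=[t\tau,(t+1)\tau)$.

The events that $x$ has a recovery time in $I_t$ are independent, and have probability $\rho:=1-e^{-\tau}$. We may therefore realise them as $\{\alpha(x,t)=\beta(x,t+1)=1\}$, where all the variables $\alpha$ and $\beta$ are independent Bernoulli variables with mean $\sqrt\rho$, independent of the arrows. Call $(x,t)$ \emph{safe} if $\alpha(x,t)=\beta(x,t)=0$. Vertices are safe independently, each with probability at least $1-2\sqrt\tau=1-e^{-4H}$. If $(x,t)$ is safe, then $x$ has no recovery time in $I_{t-1}\cup I_t$.

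Give $(x,t)$ one \emph{mark} pointing to $y$ for each arrow from $x$ to $y$ during $I_t$. Give it also an independent Poisson$(2H)$ number of marks pointing to $x$. In total there are Poisson$(4H)$ marks, whose targets are independent with law $\mu_x$, where $\mu_x(x)=\frac12$ and $\mu_x(y)=\frac{\lambda(x,y)}{2\Lambda}$ for $y\neq x$.

Delete all the marks of $(x,t)$ if it is not safe, and let $L$ be the number which remain. Then
\[
\P(L>0)\geq\left(1-e^{-4H}\right)^2\geq1-e^{-2H}.
\]
Given that $L>0$, it is a Poisson$(4H)$ variable conditioned to be positive. This dominates a Poisson$(2H)$ variable conditioned to be positive, since the likelihood ratio is increasing. Hence $L$ dominates a Poisson$(2H)$ variable. We can therefore delete further marks, without looking at their targets, so that each $(x,t)$ independently retains a Poisson$(2H)$ number of marks.

Declare the arc from $(x,t)$ to $(y,t+1)$ open if $(x,t)$ retains a mark pointing to $y$. The numbers of such marks are independent Poisson variables with means $2H\mu_x(y)$. These means are the weights in $D$, so the open arcs have the correct distribution.

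Finally, let $(x_0,0),\ldots,(x_T,T)$ be an open path with $x_0\in I$. Then $(x_t,t)$ is safe for each $t<T$. Suppose that $t<T$ and that $x_t$ is infected at time $t\tau$. Then it stays infected throughout $I_t$, and so $x_{t+1}$ is infected at some time in $I_t$. If $t+1<T$, then $x_{t+1}$ has no recovery time in $I_t$, and so it is infected at time $(t+1)\tau$. By induction, $x_{T-1}$ is infected at time $(T-1)\tau$, and hence almost surely also at time $T\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:contact}]
Choose $H\geq10^6$ with $2e^{-H/4}\leq\varepsilon$, and let $C:=8He^{8H}=2H/\tau$. The network in Lemma \ref{l:compare} is translation invariant on $\Z^{d+1}$, with total weight $W=2H$. Its arcs are given by the pairwise linearly independent vectors $(y,1)$, each of weight at most $H$, and so $W^*\geq H$. By Lemma \ref{l:lattice}, with probability at least $1-2e^{-H/4}$ there are arbitrarily long open paths from the origin. On this event the contact process survives forever.
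\end{proof}

\begin{proof}[Proof of Corollary \ref{c:regular}]
Let $H:=2\cdot10^6$ and $C:=8He^{8H}$. Then $\Lambda=\lambda k\geq2H/\tau$ and $\tau\geq1/C$. The network in Lemma \ref{l:compare} contains the network of Section \ref{s:degree}, so both statements follow from Theorem \ref{t:degree}.
\end{proof}

\end{document}
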